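\documentclass{amsart}
\usepackage{amssymb,hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{assm}[thm]{Assumption}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\bT}{\mathbf T}
\newcommand{\bS}{\mathbb S}
\newcommand{\cA}{\mathcal A}
\newcommand{\cH}{\mathcal H}
\newcommand{\sK}{\mathsf K}
\newcommand{\sJ}{\mathsf J}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Tr}{\mathrm{Tr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\git}{/\!\!/}
\newcommand{\pair}[2]{\langle\!\langle #1,#2\rangle\!\rangle}

\title[mod $p$ quantum Hikita for quivers]{The mod $p$ Quantum Hikita Conjecture for Quiver Gauge Theories}
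\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Bai and Lee conjectured that, in characteristic $p$, the quantum Hikita isomorphism carries the Frobenius center of a quantized symplectic singularity to the quantum Steenrod operations of its mirror. We construct the isomorphism and prove this compatibility for every good quiver gauge theory, for all cohomology classes and all large $p$. The quiver is arbitrary, and the torus fixed points need not be isolated. We also show that the specialized quantum Steenrod operations of a conical symplectic resolution with a suitable weight one action are conjugate to the classical ones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Context and overview}
Three-dimensional mirror symmetry relates the Higgs branch of a gauge theory to its Coulomb branch. The quantum Hikita conjecture of Kamnitzer--McBreen--Proudfoot \cite{KMP} is a precise form of this relation. It compares two $D$-modules. One is the quantum $D$-module of the Higgs branch, with the loop parameter $t$ set equal to the weight $\hbar$ of the symplectic form. The other is the module of twisted traces of the quantized Coulomb branch.

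Bai and Lee \cite{BL} observed that both modules acquire a large commutative algebra of endomorphisms modulo $p$. On the Higgs side it consists of the quantum Steenrod operators. On the Coulomb side it comes from Lonergan's Frobenius-constant quantization \cite{Lon}. They conjectured that the two algebras correspond, proved this for Springer resolutions and hypertoric varieties, and proposed Higgs and Coulomb branches as the general setting.

Their proof identifies both actions with the $p$-curvature on classes of degree two. It needs isolated fixed points and a cohomology ring generated in degree two. A general Nakajima variety has neither property. We prove the correspondence for quiver gauge theories by a method that treats all degrees at once.

\subsection{Motivations and main results}
The conjecture concerns conical varieties, so we consider \emph{good} theories, those whose Coulomb branch is conical with no generators of degree one. Let $X$ be the Higgs branch (written $X^!$ in \cite{BL}), $F$ the flavor torus, and $\cA$ the quantized Coulomb branch algebra. Write $M_{eq}$ for the module of twisted traces and $M_{Kah}$ for the specialized quantum $D$-module. Precise definitions are in Sections \ref{sec:hikita} and \ref{sec:statement}.

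\begin{thm}[see Theorem \ref{thm:main}]\label{thm:intro}
For every good quiver gauge theory and generic stability condition there is an isomorphism of $D$-modules
\[
\Phi\colon M_{eq}\xrightarrow{\ \sim\ }M_{Kah},\qquad \Phi(1)=1,
\]
defined over $\Z[1/n]$ for some $n$. For every prime $p\nmid n$ and every weight zero function $a$ on the deformed Coulomb branch over $\Fp$,
\[
\Phi\circ\Lambda(a)=\Sigma_{\bar a}|_{\hbar=t}\circ\Phi .
\]
Here $\Lambda$ is Lonergan's map, $\Sigma$ is the quantum Steenrod operator, and $\bar a\in H_F^*(X;\Fp)$ corresponds to $a$ under the Hikita isomorphism.
\end{thm}

Loops and multiple arrows are allowed, and the Coulomb branch need not have a symplectic resolution. Tensoring with $\C$ gives the $D$-module isomorphism predicted in \cite{KMP}.

\begin{rem}\label{rem:roots}
The conjectures of \cite{KMP,BL} also predict that the equivariant roots of the Coulomb branch coincide with the K\"ahler roots of $X$. We do not prove this assertion, which does not involve $p$. We invert $1-z^\nu$ for the roots $\nu$ of both kinds, and take the exponents of $z$ in a monoid containing both. We give no explicit bound on $n$.
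\end{rem}

The main step on the Higgs side applies beyond quiver varieties. Put $\bT=F\times\Gm$, and let $\St$ be the classical total Steenrod power.

\begin{thm}\label{thm:shift}
Let $X$ be a conical symplectic resolution satisfying Assumption \ref{assm}, such as a Nakajima variety of a good theory, a smooth hypertoric variety, or $T^*(G/P)$. There is a pairing $\bS_0$ between $H_\bT^*(X)$ and $H_F^*(X)$, defined in characteristic zero, with the following property. For all large $p$ its reduction is nondegenerate, and
\[
\bS_0\bigl(\Sigma_a|_{\hbar=t}\,x,\ \gamma\bigr)=\bS_0\bigl(x,\ \St(a)\gamma\bigr)\qquad\text{for all }a\in H_F^*(X;\Fp).
\]
\end{thm}

Thus a single operator, independent of $p$, conjugates all specialized quantum Steenrod operators to classical ones.

\begin{cor}\label{cor:poles}
For a good quiver gauge theory and large $p$, every $\Sigma_a|_{\hbar=t}$ is a rational function of the K\"ahler variables. The orders of its poles are bounded independently of $a$ and $p$.
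\end{cor}

\subsection{Methods}
We identify both $D$-modules with the dual of the \emph{classical} cohomology $H_F^*(X)$.

For the quantum $D$-module, we count sections of the $X$-bundle over $\PP^1$ in which the symplectic form is twisted by $\mathcal O(1)$. The weight of the form is then $t$ over $0$ and zero over $\infty$. Moving $p$ marked points from $0$ to $\infty$ turns a quantum Steenrod operator into a classical one. Viewed as an operator on ordinary cohomology, this count can be very degenerate. We show that it is nondegenerate as a pairing, that is, as a map to compactly supported cohomology.

For the Coulomb branch, we write down a twisted trace $\Tr_h$ for each tautological class $h$, as a sum of integrals over toric varieties. The trace identity reduces to the projection formula. Compatibility with Frobenius reduces to the invariance of $s^p-\hbar^{p-1}s$ under $s\mapsto s+\hbar$.

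A quasimap computation shows that the two constructions agree. The classical Hikita theorem bounds the rank of $M_{eq}$, which gives an isomorphism of formal $D$-modules. Finally, the section counts are integers of polynomial growth, and a P\'olya--Carlson theorem shows that the isomorphism is rational.

\subsection{Related work}
The closest work is that of Dinkins--Karpov--Krylov \cite{DKK}. They prove a quasimap refinement of the quantum Hikita conjecture in characteristic zero, for ADE quivers with minuscule framings and for the Jordan quiver. We follow their strategy of matching solutions and bounding the rank. Their solutions are indexed by isolated fixed points, while ours are indexed by cohomology classes. They also record the expectation that the capped vertex intertwines Steenrod operations. Formula \eqref{eq:descendant} below establishes this for Gromov--Witten theory at $\hbar=t$. Xu \cite{Xu} proved an analogous statement for monotone quotients.

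We use the classical Hikita theorem for arbitrary quivers from the recent preprint \cite{OAI}, only through the inequality (C3) below.

The degeneration in Proposition \ref{prop:steenrod} is due to Lee \cite{Lee}. He used the conical shift to compare divisor operations with the $p$-curvature when the fixed points are isolated; see also \cite{EV}. More recent comparisons with the $p$-curvature include \cite{BLP,Sei,pc}. Our traces are formal analogues of the sphere trace of Gaiotto--Okazaki \cite{GO} (see also \cite{Zha}). The Lagrangian subspaces in their definition are familiar from Webster's work on Koszul duality \cite{Web}.

\subsection{Organization of the paper}
Section 2 defines the two $D$-modules and lists the results we quote. Section 3 introduces the operators in characteristic $p$ and states the main theorem. Section 4 contains the proofs.

\section{Quantum Hikita conjecture}\label{sec:hikita}

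Throughout, $R=\Z[1/n]$, where $n$ is even and is replaced by a multiple finitely many times. The prime $p$ never divides $n$.

\subsection{Quiver gauge theories}
Fix a finite quiver with vertex set $I$, and vectors $\mathbf v\in\Z_{>0}^I$ and $\mathbf w\in\Z_{\ge0}^I$. Put
\[
G=\prod_iGL(v_i),\qquad N=\bigoplus_{i\to j}\mathrm{Hom}(\C^{v_i},\C^{v_j})\oplus\bigoplus_i\mathrm{Hom}(\C^{w_i},\C^{v_i}).
\]
Let $T\subset G$ be the diagonal torus, with equivariant parameters $s=(s_a)$ and Weyl group $W$. A cocharacter $d$ of $T$ has a class $[d]\in\pi_1(G)=\Z^I$.

The flavor torus $F$ is the product of one $\Gm$ for each arrow and the diagonal tori of the $GL(w_i)$. Its equivariant parameters are $\lambda$. It contains the scalars of $N$. Our results for a subtorus of $F$ follow by base change.

The letter $\alpha$ runs over all roots of $G$, and $\xi$ runs over the weights of $T\times F$ on $N$, with multiplicity. We assume that the theory is \emph{good}:
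\begin{equation}\label{eq:good}
\sum_\xi|\xi(d)|-\sum_\alpha|\alpha(d)|\ge2\qquad\text{for all }d\ne0 .
\end{equation}

Let $\bT=F\times\Gm$, and let $\hbar$ be the basic character of $\Gm$. The torus $T\times\bT$ acts on $V=N\oplus N^*$ with weights $\xi$ and $-\xi-\hbar$. Fix a character $\theta\in\Z^I$ of $G$ with $\theta(\nu)\neq0$ for all $0<\nu\le\mathbf v$. Then $G$ and $T$ act freely on their semistable loci in $V$. A point is $T$-semistable when $\theta$ lies in the cone spanned by the weights in its support. Put
\[
\Pi=\{\pm\nu:0<\nu\le\mathbf v\}\cap\{\theta>0\},\qquad P=\Z_{\ge0}\Pi .
\]

An \emph{indicator} is a nonzero cocharacter with entries in $\{0,1\}$, or the negative of one. Every cocharacter is a sum of at least $\|d\|_\infty$ indicators:
\begin{equation}\label{eq:layers}
d=\sum_{k\ge1}1_{\{d\ge k\}}-\sum_{k\ge1}1_{\{d\le-k\}} .
\end{equation}

\begin{lem}\label{lem:comb}
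\begin{enumerate}
\item Suppose that the sum $V_{d\ge0}$ of the weight spaces that are nonnegative on $d$ contains a $T$-semistable point. Then $[d]\in P$ and $\theta(d)\ge\|d\|_\infty$.
\item For $d\ne0$, the number $c(d)=\#\{\xi:\xi(d)\ne0\}-\#\{\alpha:\alpha(d)\ne0\}$ is at least $2$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The $T$-weights of $V$ have the form $s_a-s_b$ or $\pm s_a$. A weight that is nonnegative on $d$ is therefore nonnegative on each summand $d'$ of \eqref{eq:layers}. So $\theta(d')\ge0$, and genericity gives $\theta(d')\ge1$ and $[d']\in\Pi$.

(2) Add an index $\infty$ with $d_\infty=0$, and partition the indices into the $r\ge2$ level sets of $d$. To each level set attach the indicator $d'$ of that set, or of its complement if it contains $\infty$. Each $\xi$ or $\alpha$ that is nonzero on $d$ is nonzero on exactly two of the $d'$, and the others vanish on all $d'$. Hence $2c(d)=\sum c(d')\ge2r$ by \eqref{eq:good}.
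\end{proof}

\subsection{Higgs branches}
Let $\mu$ be the moment map of $V$, and let $X=\mu^{-1}(0)\git_\theta G$. Put $\cH=\Z[s,\lambda,\hbar]^W=H^*_{G\times\bT}(\mathrm{pt})$.

Degrees of curves are taken with respect to the determinants of the tautological bundles. They lie in $P$ by Lemma \ref{lem:comb}(1), since a $G$-bundle on $\PP^1$ is induced from a cocharacter. We write $q^\beta$ for the Novikov variables and make the usual sign change
\[
z^\beta=(-1)^{\langle\det N,\beta\rangle}q^\beta .
\]
We use three facts.
\begin{itemize}
\item[(H1)] The scheme $\mu^{-1}(0)$ is a reduced, irreducible complete intersection, and $X$ is a conical symplectic resolution. Indeed, \eqref{eq:good} for indicators is the criterion of \cite[Theorem 5.6]{CB}, so \cite[Theorem 1.2]{CB} applies.
\item[(H2)] The Kirwan map $\cH\to H_\bT^*(X;\Z)$, $f\mapsto f|_X$, is surjective \cite{MN}.
\item[(H3)] There are operators $S_\nu$ on $H^*_\bT(X;\Q)$ such that quantum multiplication by $u\in H_G^2(\mathrm{pt})$ is
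\[
u\star{}=u\cup{}+\hbar\sum_{\nu\in\Pi}\langle u,\nu\rangle\frac{z^\nu}{1-z^\nu}S_\nu
\]
\cite[Theorem 10.2.1]{MO}. The $\nu$ with $S_\nu\ne0$ are the positive \emph{K\"ahler roots}.
\end{itemize}

\subsection{Coulomb branches}
Let $\cA=\bigoplus_{\nu\in\Z^I}\cA_\nu$ be the quantized Coulomb branch algebra of \cite{BFN} over $\Z$, with flavor torus $F$. It is free over its subalgebra $\cH\subset\cA_0$, and $\lambda,\hbar$ are central. Weights are normalized by $[u,a]=\hbar\langle u,\nu\rangle a$ for $a\in\cA_\nu$ and $u\in H^2_G(\mathrm{pt})$.

By \eqref{eq:good}, $\cA$ is nonnegatively graded by the monopole formula, with $\cA^0=\Z$ and $\cA^1=0$. The \emph{equivariant roots} are the nonzero weights of $\cA^{>0}_\Q/(\cA^{>0}_\Q)^2$. Again we use three facts.
\begin{itemize}
\item[(C1)] The algebra $\cA$ is generated by $\cH$ and finitely many dressed monopole operators whose charges are indicators. Their weights lie in $\pm\Pi$. See \cite[Propositions 6.2, 6.8]{BFN} and \cite{Wee}. The proof works over $\Z$: the summands in \eqref{eq:layers} lie in one closed chamber, and Chern classes of the terms of a flag generate those of its successive quotients.
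\item[(C2)] Localization embeds $\cA$ in the algebra of finite sums $\sum_\eta r_\eta\,a_\eta(s)$, where $\eta$ runs over cocharacters of $T$ and
\[
a_\eta\in\Q[s,\lambda,\hbar^{\pm1}]\bigl[(\alpha+j\hbar)^{-1}:j\in\Z\bigr]
\]
\cite[\S4, Remark 5.23]{BFN}. Elements of $\cA_\nu$ involve only $\eta$ with $[\eta]=\nu$. We have $r_0=1$, $f(s)r_\eta=r_\eta f(s+\hbar\eta)$, and
\[
r_{-\eta}r_\eta=\psi_\eta(s):=\prod_{\xi(\eta)>0}\ \prod_{j=1}^{\xi(\eta)}(\xi+j\hbar)\ \cdot\prod_{\xi(\eta)<0}\ \prod_{j=\xi(\eta)+1}^{0}(\xi+j\hbar).
\]
Our $r_\eta$ is $r^{-\eta}$ in \cite{BFN}, and we have shifted the scalar mass by $\hbar/2$.
\item[(C3)] Let $B$ be the quotient of $\cA_\Q/(\lambda,\hbar)$ by the ideal generated by the weight spaces with $\theta(\nu)\ne0$. This is the coordinate ring of the $\theta$-fixed subscheme of the Coulomb branch. The Hikita theorem \cite{OAI} identifies it with the cohomology of $X$. In particular $\dim B\le\dim H^*(X;\Q)$.
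\end{itemize}

\subsection{The two $D$-modules}
Let $\Pi_0$ be the set of $\nu\in\Pi$ such that $\nu$ or $-\nu$ is an equivariant root or a K\"ahler root. For an $R$-algebra $k$ put
\[
\sK_k=k[z^\nu:\nu\in P]\bigl[(1-z^\nu)^{-1}:\nu\in\Pi_0\bigr],\qquad\partial_uz^\nu=\langle u,\nu\rangle z^\nu .
\]
Following \cite{KMP,BL}, define
\begin{align*}
M_{eq}(k)&=\sK_k\otimes\cA_0\big/\bigl\langle\, ab-z^\nu ba:\nu\in P,\ a\in\cA_\nu,\ b\in\cA_{-\nu}\,\bigr\rangle,\\
M_{Kah}(k)&=\sK_k\otimes H^*_\bT(X;R).
\end{align*}
Both are graded $\sK_k[\lambda,\hbar]$-modules. A class $u\in H_G^2(\mathrm{pt})$ acts on the first by $\hbar\partial_u+u$ and on the second by $\hbar\partial_u+u\star{}$.

\section{Quantum Hikita conjecture mod $p$: Statement}\label{sec:statement}

\subsection{Quantum Steenrod operations}\label{ssec:qst}
Here and in \S\ref{ssec:shift} we allow a larger class of varieties.

\begin{assm}\label{assm}
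The conical symplectic resolution $X$ carries an action of a torus $\bT=F\times\Gm$ containing the conical action. The symplectic form has weight $\hbar$, the basic character of $\Gm$; thus tangent weights at fixed points come in pairs with sum $-\hbar$. There is a proper equivariant map $\pi\colon X\to\C^m$ to a representation in whose weights $\hbar$ has nonpositive coefficient.
\end{assm}

For a Higgs branch, $\pi$ is given by generators of the invariant ring. In general we record degrees using equivariant line bundles that span $H^2(X;\Q)$, and complete the Novikov ring with respect to an ample class.

The rational cohomology of $X$ is even \cite{Kal}. We may therefore assume that $H_\bT^*(X;R)$ and its compactly supported version $H^*_{\bT,c}(X;R)$ are free over $R[\lambda,\hbar]$ and dual to each other. By localization, the natural map between them has nonzero determinant $\delta(\lambda,\hbar)$. We may assume that $\delta$ is nonzero modulo $p$.

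We recall the construction of \cite{SW,Lee} in a form that does not require isolated fixed points. Let $\Gm^{rot}$ rotate $\PP^1$, with weight $t$ on $T_0\PP^1$. We use two $X$-bundles over $\PP^1$: the trivial bundle, and the bundle $E$ associated with $\mathcal O(1)$ through $\Gm\subset\bT$. Linearize $\mathcal O(1)$ trivially over $\infty$. Then $\bT\times\Gm^{rot}$ acts on $E|_\infty=X$ through $\bT$, and on $E|_0=X$ through the homomorphism to $\bT$ that pulls $\hbar$ back to $\hbar+t$.

Let $K\subset\bT\times\Gm^{rot}$ be a compact torus, or the product of one with $\mu_p$. Approximate $BK$ by a product $Y$ of projective spaces and lens spaces, and form the associated family of bundles over $Y$. We count its fiberwise sections of a fixed degree.

\emph{Compactness.} Let $\sigma$ be a holomorphic section, possibly with bubbles. The map $\pi$ contracts the bubbles, and $\pi\circ\sigma$ is a section of a sum of line bundles of nonpositive degree. So $\pi\circ\sigma$ is a constant in the trivial summands. Consequently, the sections that meet a given compact set over $0$ or $\infty$ all lie in a compact set. Choose a relatively compact neighborhood $U$ of that set. Perturb the fiberwise almost complex structure and add an inhomogeneous term. If the perturbation is small, Gromov compactness shows that such sections contained in $\overline U$ stay away from $\partial U$. We count these.

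\emph{Transversality.} Since $c_1(X)=0$, replacing a multiply covered bubble by its underlying simple curve does not change the index. For generic perturbations, configurations with bubbles therefore have codimension at least two, whatever the dimension of $Y$ \cite[Chapters 6, 8]{MS}. Evaluation at a $K$-invariant finite subset of $\PP^1$ defines an integral pseudocycle. We may pair it with integral or mod $p$ classes, provided that the class inserted at $0$ or at $\infty$ has compact support. The result lies in $H_K^*(\mathrm{pt})$. By cobordism it is independent of the choices, and it is compatible with restriction to subgroups.

Now take the trivial bundle, and let $K$ be the product of the maximal compact subgroup of $\bT$ with $\mu_p\subset\Gm^{rot}$. For $a\in H_\bT^*(X;\Fp)$, insert $x$ at $0$, the Steenrod class $a^{\otimes p}$ at the $p$th roots of unity, and $\gamma$ at $\infty$. Summing over degrees defines $\langle\Sigma_ax,\gamma\rangle$. This is the count that defines the \emph{quantum Steenrod operator} $\Sigma_a$ in \cite{Lee}. It acts compatibly on ordinary and compactly supported cohomology. For parity reasons, the odd generator of $H^*(B\mu_p;\Fp)$ does not appear.

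To set $\hbar=t$ is to restrict to $F\times\mu_p$, with $\mu_p$ embedded diagonally in $\Gm\times\Gm^{rot}$. This copy of $\mu_p$ is conjugate in $\bT^p\rtimes\mu_p$ to the group of cyclic permutations. Hence $\Sigma_a|_{\hbar=t}$ depends only on the image of $a$ in $H_F^*(X;\Fp)$.

\subsection{Frobenius-constant quantizations}
For $b\in\Fp[s,\lambda]^W$, the total Steenrod power with parameter $\hbar$ is
\begin{equation}\label{eq:St}
\St(b)=b\bigl(s^p-\hbar^{p-1}s,\ \lambda^p-\hbar^{p-1}\lambda\bigr),
\end{equation}
where the substitution is made in each variable. Lonergan constructs a ring homomorphism
\[
\Lambda\colon\cA_{\Fp}/\hbar\longrightarrow Z(\cA_{\Fp})
\]
that multiplies weights by $p$ and restricts to $\St$ on $\Fp[s,\lambda]^W$ \cite[Theorem 3.28, Proposition 3.30]{Lon}. For $a$ of weight zero, multiplication by $\Lambda(a)$ is an endomorphism of the $D$-module $M_{eq}(\Fp)$ \cite{BL}.

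\subsection{The main theorem}

\begin{thm}\label{thm:main}
For a good quiver gauge theory and suitable $R$, there is an isomorphism of graded $D$-modules $\Phi\colon M_{eq}(R)\to M_{Kah}(R)$ with the following properties.
\begin{enumerate}
\item We have $\Phi(1)=1$, and $\Phi(f)|_{z=0}=f|_X$ for $f\in\cH$.
\item For $a\in(\cA_{\Fp}/\hbar)_0$, put $\bar a=\Phi(a)|_{z=\hbar=0}\in H_F^*(X;\Fp)$. Then
\[
\Phi\circ\Lambda(a)=\Sigma_{\bar a}|_{\hbar=t}\circ\Phi\qquad\text{on }M_{eq}(\Fp).
\]
\end{enumerate}
\end{thm}

By (1), the map $a\mapsto\bar a$ is the Hikita map. In degree two, $\Phi|_{z=0}$ identifies $\cA_0^2=\cH^2$ with $H_\bT^2(X)$, and hence identifies the two rings of differential operators. Statement (2) extends to any field of characteristic $p$, and to coefficients involving $z$, since both sides are extended Frobenius-linearly.

\section{Quantum Hikita conjecture mod $p$: Proofs}

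\subsection{The conical shift pairing}\label{ssec:shift}
Let $X$ satisfy Assumption \ref{assm}. For $x\in H^*_{\bT,c}(X)$ and $\gamma\in H^*_\bT(X)$, let $\bS(x,\gamma)$ count sections of $E$ with $x$ inserted at $0$ and $\gamma$ at $\infty$. Here $K$ is the maximal compact subgroup of $\bT\times\Gm^{rot}$. For integral classes, $\bS(x,\gamma)$ is a series in $q$ with coefficients in $\Z[\lambda,\hbar,t]$.

\begin{lem}\label{lem:compare}
The series $\bS(x,\gamma)$ is the algebraic two-point Gromov--Witten series of $E$ in section classes, with $x$ and $\gamma$ pushed forward from the fibers over $0$ and $\infty$.
\end{lem}
\begin{proof}
Take $Y$ to be a product of projective spaces. Choose a smooth projective equivariant compactification $\overline X$ over which $\pi$ extends to a map to $\PP(\C^m\oplus\C)$. Since $\pi$ is proper, $X$ is the preimage of $\C^m$. The associated family $\overline E_Y$ is a smooth projective variety.

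Let $D\subset\overline E_Y$ be the pullback of the hyperplane at infinity. By Assumption \ref{assm}, it is nef on the fibers over $Y$. It has degree zero on the classes we count. A connected curve in such a class that meets the complement of $D$ is thus disjoint from $D$. The class $x$ extends by zero, and $\gamma$ extends because the cohomology of $X$ is pure. So the algebraic invariants in question are invariants of $\overline E_Y$.

These equal the symplectic invariants of $\overline E_Y$ \cite{LT,Sie}, which can be computed with any tame almost complex structure. Our perturbation data define such a structure, by the graph construction. For it, the constrained moduli space is a finite set of regular embedded spheres, all lying in $U$ by Gromov compactness. The invariant is their signed count.
\end{proof}

For $k\in\Z$ put
\[
[\chi]_k=\frac{\prod_{j\le k}(\chi+jt)}{\prod_{j\le0}(\chi+jt)},\qquad\text{so that}\qquad[\chi]_{k+l}=[\chi]_k\,[\chi+kt]_l .
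\]
If a line bundle on $\PP^1$ has degree $k$ and weight $\chi$ at $\infty$, then $H^0-H^1$ has Euler class $\chi[\chi]_k$. Let
\[
\sJ x=x+\sum_{\beta\ne0}q^\beta\,\ev_{2*}\Bigl(\frac{\ev_1^*x}{t-\psi_2}\cap[\overline M_{0,2}(X,\beta)]^{vir}\Bigr)
\]
be the fundamental solution, and let $\sJ^-$ be the same operator with $t$ replaced by $-t$. Recall that $\sJ(u\star x)=(t\partial_u+u)\sJ x$, and that $\sJ^{-1}$ is the adjoint of $\sJ^-$.

Let $Z$ run over the components of $X^\bT$. For an equivariant Chern root $\chi$ of the normal bundle $N_Z$, let $k_\chi$ be the coefficient of $\hbar$ in $\chi$. Let $d_Z$ be the degree of the constant section of $E$ through $Z$. Let $\varphi$ be the substitution $\hbar\mapsto\hbar+t$ on $H^*_\bT(Z)=H^*(Z)[\lambda,\hbar]$.

A torus-fixed stable section of $E$ is a constant section with bubble trees over $0$ and $\infty$. Virtual localization gives the standard factorization (\cite[\S8.2]{MO}, \cite{Iri})
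\begin{equation}\label{eq:factor}
\bS(x,\gamma)=\pair{\sJ x}{\sJ^-\gamma},\qquad
\pair y\gamma:=\sum_Zq^{d_Z}\int_Z\frac{\varphi(y|_Z)\,\gamma|_Z}{\prod_{\chi\in N_Z}\chi[\chi]_{k_\chi}} .
\end{equation}
This formula extends $\bS$ to all $x\in H_\bT^*(X)$. Since $\delta x$ has compact support, the only denominator needed is $\delta(\lambda,\hbar+t)$. In particular $\bS$ is regular along $\hbar=0$.

Define $\bS_0=\bS|_{\hbar=0}$. It turns multiplication by $\hbar$ in the first argument into multiplication by $t$. \emph{In the values of $\bS_0$ we rename $t$ as $\hbar$.} Then $\bS_0$ is an $R[\lambda,\hbar]$-bilinear pairing between $H^*_\bT(X;R)$ and $H_F^*(X;R)[\hbar]$, with coefficients in $R[\lambda,\hbar][\delta^{-1}]$.

The virtual classes of $X$ in nonzero degrees are divisible by $\hbar$ \cite{BMO}. Also, $\varphi(u|_Z)=u|_Z+t\langle u,d_Z\rangle$ for a divisor $u$. So \eqref{eq:factor} gives, for $x$ and $\gamma$ independent of $q$,
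\begin{equation}\label{eq:horizontal}
\bS_0(u\star x,\gamma)=\hbar\partial_u\bS_0(x,\gamma)+\bS_0(x,u\gamma).
\end{equation}

\begin{prop}\label{prop:nondeg}
The Gram determinant of $\bS_0$ is a monomial in $q$ times a series with nonzero constant term. Hence $\bS_0$ is nondegenerate, and remains so modulo all large $p$.
\end{prop}
\begin{proof}
We have $\det\sJ=1+O(q)$, and likewise for $\sJ^-$. By \eqref{eq:factor}, it suffices to show that the Gram determinant of $\pair\cdot\cdot$, in a basis of $H_\bT^*(X;\Q)$, has neither a zero nor a pole along $\hbar=0$.

Let $\tau$ be a generic cocharacter of $\bT$ close to the conical direction. It contracts $X$ and satisfies $\hbar(\tau)<0$. Put $b_Z=\dim H^*(Z;\Q)$, and in this proof replace Chern roots by their weights. The restriction map $H^*_\bT(X)\to\bigoplus_ZH^*_\bT(Z)$ is triangular for the Bia\l ynicki-Birula filtration. Up to a nonzero constant, its determinant is
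\[
e=\prod_Z\ \prod_{\chi\in N_Z,\ \chi(\tau)<0}\chi^{b_Z}.
\]
Up to a constant and a monomial in $q$, the Gram determinant is therefore
\[
\varphi(e)\cdot e\cdot\prod_Z\prod_{\chi\in N_Z}\bigl(\chi[\chi]_{k_\chi}\bigr)^{-b_Z}.
\]
No factor of $\varphi(e)$ is a multiple of $\hbar$. The factors of $e$ that are multiples of $\hbar$ are the weights $\chi=k\hbar$ with $k>0$. The expression $\chi[\chi]_{k_\chi}$ contains the factor $\chi$ exactly when $k_\chi\ge0$, and all its other factors involve $t$. So it vanishes to first order along $\hbar=0$ for these same weights, and is a unit there for all others. The orders cancel.
\end{proof}

\begin{prop}\label{prop:steenrod}
Modulo $p$ we have $\bS_0(\Sigma_a|_{\hbar=t}\,x,\gamma)=\bS_0(x,\St(a)\gamma)$ for all $a\in H_F^*(X;\Fp)$.
\end{prop}
\begin{proof}
After multiplying by $\delta$, we may assume that $x$ has compact support. Let $K$ be the product of the maximal compact subgroup of $F$ with $\mu_p\subset\Gm^{rot}$. It acts on $E|_0$ with $\hbar=t$, and on $E|_\infty$ with $\hbar=0$.

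For $0<r<\infty$, mark the points $r\zeta$ with $\zeta\in\mu_p$. The action of $\mu_p$ identifies the fibers over these points with $E|_r\cong X$, so $a^{\otimes p}$ is a $K$-equivariant class on their product. Count sections of $E$ with insertions $x$, $a^{\otimes p}$ and $\gamma$. The count does not depend on $r$.

As $r$ tends to $0$ or $\infty$, the marked curve breaks $K$-equivariantly into two components. One carries $E$. The other carries the trivial bundle and the $p$ points. The compactness and transversality arguments of \S\ref{ssec:qst} apply to the whole family $r\in[0,\infty]$. We apply the gluing theorem \cite[Chapters 10, 11]{MS} over $Y$, as in the proof of \cite[Theorem 1.1]{Lee}. At $r=0$ it gives $\bS_0(\Sigma_a|_{\hbar=t}\,x,\gamma)$. At $r=\infty$ it gives
\[
\bigl\langle\Sigma_a|_{\hbar=0}\,x',\ \gamma\bigr\rangle,
\]
where $x'$ is the compactly supported class dual to $\bS_0(x,\cdot)$.

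In the last expression $K$ acts on $X$ only through $F$. The restriction of the universal Poisson deformation to a generic line is a smooth $F$-equivariant family $X_\epsilon$, with $X_\epsilon$ affine for $\epsilon\ne0$ \cite{Nam}. Trivialize this family $K$-equivariantly over a large compact subset of $X$. For small $\epsilon$, the complex structure of $X_\epsilon$ is an admissible perturbation with no nonconstant spheres. Only constant maps contribute, and they give $\Sigma_a|_{\hbar=0}=\St(a)\cup{}$.
\end{proof}

Propositions \ref{prop:nondeg} and \ref{prop:steenrod} prove Theorem \ref{thm:shift}.

\subsection{The $D$-module of twisted traces}
We return to a good quiver gauge theory. For a cocharacter $d$ of $T$, consider the Lagrangian subspace
\[
U_d=\bigoplus_{\xi(d)\ge0}N_\xi\ \oplus\bigoplus_{\xi(d)<0}N_\xi^*\ \subset\ V_{d\ge0}.
\]
The quotient $U_d\git T$ is a smooth toric variety, possibly empty. Only finitely many such varieties occur.

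Its $F$-fixed locus is compact. To see this, consider a monomial on $U_d$ that is invariant under $T\times F$. Pairing its weight with $d$ shows that it involves no summand $N_\xi^*$. Pairing with the scalars in $F$ then shows that it is constant.

Using $F$-equivariant localization, put
\[
\int_dg=(-1)^{\#\{\xi\,:\,\xi(d)<0\}}\int_{U_d\git T}g\ \in\ \Q(\lambda,\hbar).
\]
Here $\hbar$ is an independent scalar, and $g$ may be any element of
\[
\mathcal L=\Q[s,\lambda,\hbar^{\pm1}]\bigl[(\alpha+j\hbar)^{-1}:j\ne0\bigr].
\]

\begin{lem}\label{lem:wall}
Let $S$ be the multiset of weights $\xi$ such that exactly one of $\xi(d)$ and $\xi(d')$ is negative. Then $\int_dg\prod_{\xi\in S}\xi=\int_{d'}g\prod_{\xi\in S}\xi$ for $g\in\mathcal L$.
\end{lem}
\begin{proof}
The $F$-equivariant Euler class of $U_d/(U_d\cap U_{d'})$ is $\prod_S\xi$, with one sign for each $\xi\in S$ that is negative on $d$. By the projection formula, the left side is
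\[
(-1)^{\#\{\xi\,:\,\xi(d)<0,\ \xi(d')<0\}}\int_{(U_d\cap U_{d'})\git T}g .
\]
This is symmetric in $d$ and $d'$.
\end{proof}

\begin{lem}\label{lem:simple}
For $a\in\cA$, the coefficients $a_\eta$ in (C2) have at most simple poles along each hyperplane $\alpha+j\hbar=0$.
\end{lem}
\begin{proof}
Apply the localization theorem to the corresponding subtorus of codimension one. No weight $\xi+j'\hbar$ is trivial on it, because $\xi$ involves the scalar mass. Its fixed locus in the variety of triples of \cite{BFN} is thus its fixed locus in the affine Grassmannian. The only affine roots proportional to $\alpha+j\hbar$ are $\pm(\alpha+j\hbar)$. So the fixed locus is a disjoint union of points and of projective lines with these tangent weights. Their homology classes have at most simple poles when written in terms of fixed points.
\end{proof}

For $h\in\Q[s,\lambda,\hbar]^W$ and $a\in\cA_0$, let $a_0$ be the coefficient of $r_0$ in $a$, and define
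\begin{equation}\label{eq:trace}
\Tr_h(a)=\frac1{|W|}\sum_dz^{[d]}\int_dh(s)\,a_0(s+\hbar d)\prod_\alpha\alpha(s).
\end{equation}
The integrand lies in $\mathcal L$ by Lemma \ref{lem:simple}. The sum lies in $\Q(\lambda,\hbar)[\![P]\!]$ by Lemma \ref{lem:comb}(1).

\begin{prop}\label{prop:trace}
\begin{enumerate}
\item The functional $\Tr_h$ descends to $M_{eq}(\Q)$. It satisfies $\Tr_h(u\cdot m)=\hbar\partial_u\Tr_h(m)+\Tr_{uh}(m)$.
\item For $f\in\cH$, the series $\Tr_h(f)$ is a rational function of $z$.
\item For $f,h\in\cH$, the series $\Tr_h(f)$ reduces modulo all large $p$, with a bound independent of $f$ and $h$. For $b\in\Fp[s,\lambda]^W$,
\[
\Tr_h\bigl(\St(b)f\bigr)=\Tr_{\St(b)h}(f)\pmod p .
\]
\end{enumerate}
\end{prop}
\begin{proof}
(1) Let $a\in\cA_\nu$ and $b\in\cA_{-\nu}$. Put $g_\eta(s)=\psi_\eta(s)\,b_{-\eta}(s+\hbar\eta)\,a_\eta(s)$. By (C2) and the identity $\psi_{-\eta}(s)=\psi_\eta(s-\hbar\eta)$,
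\[
(ba)_0=\sum_{[\eta]=\nu}g_\eta(s),\qquad(ab)_0=\sum_{[\eta]=\nu}g_\eta(s-\hbar\eta).
\]
To prove $\Tr_h(ab)=z^\nu\Tr_h(ba)$, it therefore suffices to show that
\begin{equation}\label{eq:shift}
\int_{d+\eta}h\,g_\eta(s+\hbar d)\prod_\alpha\alpha=\int_dh\,g_\eta(s+\hbar d)\prod_\alpha\alpha .
\end{equation}
The product $\prod_\alpha\alpha$ vanishes to second order on each root hyperplane. By Lemma \ref{lem:simple}, the integrand is thus $\psi_\eta(s+\hbar d)$ times an element of $\mathcal L$. Suppose that exactly one of $\xi(d)$ and $\xi(d+\eta)$ is negative. Then $j=-\xi(d)$ occurs in the product defining $\psi_\eta$, and contributes the factor $\xi$ to $\psi_\eta(s+\hbar d)$. So Lemma \ref{lem:wall} gives \eqref{eq:shift}. The formula for $u\cdot m$ follows from $u(s+\hbar d)=u(s)+\hbar\langle u,[d]\rangle$.

(2) On each face of the arrangement $\{\xi(d)=0\}$, the space $U_d$ is constant, so the summand is $z^{[d]}$ times a polynomial in $d$. Each face that contributes is a rational cone on which $\theta(d)\ge\|d\|_\infty$. The sum over its lattice points is rational.

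(3) The only denominators are $|W|$ and the tangent weights of finitely many toric varieties. By \eqref{eq:St}, $\St(b)(s+\hbar d)=\St(b)(s)$ modulo $p$.
\end{proof}

\begin{lem}\label{lem:span}
For suitable $R$, there are homogeneous $f_1,\dots,f_\ell\in\Z[s]^W$, with $\ell\le\dim H^*(X;\Q)$, that span $M_{eq}(R)$ over $\sK_R[\lambda,\hbar]$.
\end{lem}
\begin{proof}
By (C1), the commutative algebra $\cA_R/(\lambda,\hbar)$ is generated by $R[s]^W$ and finitely many homogeneous elements $g_j$ with weights in $\pm\Pi$. Discard those that are redundant over $\Q$, and enlarge $R$. The remaining $g_j$ have weights in $\pm\Pi_0$.

The quotient $B_R$ by the $g_j$ is a graded quotient of $R[s]^W$, and $B_R\otimes\Q=B$. By (C3), after enlarging $R$ it is spanned by elements $f_1,\dots,f_\ell$ as in the statement.

In $M_{eq}(R)/(\lambda,\hbar)$, the defining relations give $(1-z^\nu)g_jg'=0$ whenever $g_j$ has weight $\pm\nu$, with $\nu\in\Pi_0$, and $g'$ has the opposite weight. Since $1-z^\nu$ is invertible, this module is a quotient of $\sK_R\otimes B_R$. The graded Nakayama lemma finishes the proof.
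\end{proof}

\subsection{The quantum $D$-module}
For $f\in\cH$, let $I_f$ be the vertex function with descendant $f$. It counts quasimaps $\PP^1\to X$ that are nonsingular at $\infty$, with $f$ inserted at $0$, and takes values in localized equivariant cohomology through evaluation at $\infty$.

Let $\mathcal G$ be the multiset consisting of the roots $\alpha$, the weights $-\alpha-\hbar$, and $\dim T$ copies of $-\hbar$. Up to trivial summands, $TX=V-\mathcal G$. For every $y\in\Q(\lambda,\hbar,t)[s]^W$, abelianization gives
\begin{equation}\label{eq:abel}
\int_Xy\,I_f=\frac1{|W|}\sum_dq^{[d]}\int_{V\git T}y(s)\,f(s+td)\,\frac{\prod_{\chi\in\mathcal G}\chi[\chi]_{\chi(d)}}{\prod_{\chi\in V}[\chi]_{\chi(d)}} .
\end{equation}
Every linear factor in a denominator of the integrand involves $t$, so the localized integrals are defined.

This is the formula of \cite{Webb} with an insertion, and we recall how it arises. The rotation-fixed quasimaps are indexed by dominant $d$. They form the zero locus of $\mu$ in $V_{d\ge0}^{ss}/G_{d\ge0}$, where $G_{d\ge0}$ is the parabolic subgroup of $d$ and $\mu$ takes values in the nonnegative part of $\mathfrak g^*$. A weight $\chi$ of the deformation complex contributes the cohomology of $\mathcal O(\chi(d))$. Its fixed part is the weight $\chi$, present when $\chi(d)\ge0$. Push forward along $G\times_{G_{d\ge0}}V_{d\ge0}\to V$, using localization on $G/G_{d\ge0}$. Then apply the equivariant form of Martin's formula, $\int_{V\git G}y=|W|^{-1}\int_{V\git T}y\prod_\alpha\alpha$ \cite{HP}.

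\begin{lem}\label{lem:kappa}
There are classes $\kappa(f)\in H^*_\bT(X;\Q)[t][\![P]\!]$, homogeneous of the same degree as $f$, such that
\[
\sJ\kappa(f)=I_f,\qquad\kappa(f)|_{q=0}=f|_X,\qquad\kappa(1)=1 .
\]
\end{lem}
\begin{proof}
For $k\ne0$, the product $[\chi]_k[-\chi-\hbar]_{-k}$ has degree one in $t$. So for $f=1$, the term of \eqref{eq:abel} indexed by $d$ is $O(t^{-c(d)})$. By Lemma \ref{lem:comb}(2), (H2) and Poincar\'e duality, $I_1=1+O(t^{-2})$.

By (H1), Zhou's wall-crossing theorem applies \cite[Theorem 1.11.1]{Zho}. It expresses the difference between quasimap and Gromov--Witten invariants with at least two markings through the nonnegative powers of $t$ in $t(I_1-1)$. These vanish. Hence $\sJ$ can equally be computed from $0^+$-stable quasimaps. For the equivariant statement, apply the theorem to the finite approximations of the Borel construction, which are GIT quotients of the same kind.

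Let $\kappa(f)$ be the capped vertex. That is, take the quasimap graph space with one marked point lying over $\infty$, insert $f$ at $0$, and push forward along evaluation at the marked point. Evaluation is proper, so $\kappa(f)$ is polynomial in all equivariant parameters. Localization for $\Gm^{rot}$ expresses $\kappa(f)$ as the adjoint of $\sJ^-$ applied to $I_f$ (\cite[\S5]{CK}, \cite[\S7.4]{Oko}). Thus $\kappa(f)=\sJ^{-1}I_f$. Finally, $\sJ=1+O(t^{-1})$ forces $\kappa(1)=1$.
\end{proof}

The next proposition connects the two sides. The vertex $I_f$ can have a pole at $\hbar=t$ \cite{DKK}, so we form the pairing before specializing.

\begin{prop}\label{prop:match}
For $f\in\cH$ and $h\in\Q[s,\lambda]^W$, we have $\bS_0\bigl(\kappa(f)|_{t=\hbar},\,h|_X\bigr)=\Tr_h(f)$.
\end{prop}
\begin{proof}
For a weight $\chi$ of $T\times\bT$, let $\chi\langle d\rangle$ be $\chi(d)$ plus the coefficient of $\hbar$ in $\chi$.

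\emph{Step 1.} We claim that
\begin{equation}\label{eq:twisted}
\pair{I_f}h=\frac1{|W|}\sum_dq^{[d]}\int_{V\git T}h(s)\,f(s+td,\lambda,\hbar+t)\,\frac{\prod_{\chi\in\mathcal G}\chi[\chi]_{\chi\langle d\rangle}}{\prod_{\chi\in V}[\chi]_{\chi\langle d\rangle}} .
\end{equation}
On a $\bT$-fixed component of $X$ or of $V\git T$, the variables $s$ restrict to $\rho(\lambda,\hbar)$ plus a nilpotent, for some homomorphism $\rho\colon\bT\to T$. Let $d_\rho$ be the coefficient of $\hbar$ in $\rho$, and put $k_\chi=\chi\langle d_\rho\rangle$. On that component $\varphi(\chi)=\chi+k_\chi t$, and on a component $Z$ of $X^\bT$ we have $d_Z=[d_\rho]$. Put
\[
m(\chi)=\frac{\chi+k_\chi t}{\chi[\chi]_{k_\chi}} .
\]
This equals $1$ if $k_\chi=0$. Otherwise it is regular and invertible at $s=\rho$.

Fix one $W$-orbit of the finitely many points $\rho$. By interpolation, choose $y\in\Q(\lambda,\hbar,t)[s]^W$ that vanishes to high order on the other orbits and satisfies, to high order at each point of the chosen orbit,
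\[
\varphi(y)=h\prod_{\chi\in V}m(\chi)\prod_{\chi\in\mathcal G}m(\chi)^{-1}.
\]
On a component $Z$ belonging to this orbit, the right side is $h\,\varphi(e(N_Z))/\prod_{\chi\in N_Z}\chi[\chi]_{k_\chi}$. The contribution of the orbit to $\pair{I_f}h$ is therefore $q^{[d_\rho]}\varphi\bigl(\int_Xy\,I_f\bigr)$.

Evaluate this by \eqref{eq:abel} and localization on $V\git T$. The identity $[\chi]_{k+l}=[\chi]_k[\chi+kt]_l$ gives
\[
\varphi\bigl(\chi[\chi]_{\chi(d)}\bigr)\,m(\chi)^{-1}=\chi[\chi]_{\chi\langle d+d_\rho\rangle}.
\]
Apply this to each $\chi\in\mathcal G$, and to each $\chi\in V$ normal to the fixed component, where the extra factor $\chi$ comes from the normal Euler class. For the remaining $\chi\in V$ we have $k_\chi=0$, and nothing changes. Also, $\varphi$ turns $f(s+td)$ into $f(s+t(d+d_\rho),\lambda,\hbar+t)$. We obtain exactly the contribution of $\rho$ to the term $d+d_\rho$ of \eqref{eq:twisted}. Summing over all orbits proves the claim.

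\emph{Step 2.} We specialize \eqref{eq:twisted} to $\hbar=0$. The weights of $V$ with $\chi\langle d\rangle\ge0$ are those of $U_d$. For every other weight, $[\chi]_{\chi\langle d\rangle}^{-1}$ contains the factor $\chi$. These factors turn the integral into one over $U_d\git T$. That variety has compact $F$-fixed locus, and all remaining denominators involve $t$. So \eqref{eq:twisted} is regular along $\hbar=0$.

At $\hbar=0$, the remaining factors cancel in pairs:
\begin{itemize}
\item The weights $\xi$ and $-\xi-\hbar$ of $V$ give $(-1)^{\xi(d)}$ if $\xi(d)\ge0$, and $-(-1)^{\xi(d)}$ otherwise.
\item The weights $\alpha$ and $-\alpha-\hbar$ of $\mathcal G$ give $(-1)^{\alpha(d)}\alpha$.
\item Each weight $-\hbar$ of $\mathcal G$ gives $1$.
\end{itemize}
The signs convert $q^{[d]}$ into $z^{[d]}$ and $\int_{U_d\git T}$ into $\int_d$. After renaming $t$ as $\hbar$, we obtain \eqref{eq:trace}. Thus $\pair{I_f}h|_{\hbar=0}=\Tr_h(f)$.

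\emph{Step 3.} By \eqref{eq:factor} and Lemma \ref{lem:kappa}, $\bS(\kappa(f),h)=\pair{I_f}{\sJ^-h}$. Expand $\sJ^-h-h$ in a tautological basis of $H^*_\bT(X)$. The coefficient of each $q^\beta$ is a rational function whose expansion in $t^{-1}$ has coefficients in $\hbar\Q[\lambda,\hbar]$, because the virtual classes are divisible by $\hbar$. Such a function vanishes along $\hbar=0$. By Step 2, $\pair{I_f}\cdot$ is regular there on tautological classes. So $\pair{I_f}{\sJ^-h}$ and $\pair{I_f}h$ agree at $\hbar=0$.
\end{proof}

\begin{lem}\label{lem:rational}
The values of $\bS_0$ are rational functions of $z$.
\end{lem}
\begin{proof}
We use the following theorem \cite{BCNZ}. If a $D$-finite power series in several variables has integer coefficients $c_\beta$ with $\log^+|c_\beta|=o(|\beta|)$, then it is rational.

Let $x$ and $\gamma$ run over integral classes that form rational bases of $H^*_{\bT,c}(X)$ and $H^*_F(X)$. A section of $E$ determines a $G$-bundle of some type $d$, and its generic value is a semistable point of $U_d$. So $\bS_0(x,\gamma)$ is supported in $P$. Its coefficients are homogeneous polynomials in $\Z[\lambda,\hbar]$. Their degree does not depend on the section class, since $c_1(X)=0$.

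Set $\hbar=1$. Collect the coefficients of all monomials in $\lambda$ up to the largest such degree, for all $x$ and $\gamma$, into one finite vector $\mathbf y=\sum_{\beta\in P}\mathbf y_\beta z^\beta$ with integer entries. Quantum multiplication on compactly supported classes is adjoint to (H3). Hence \eqref{eq:horizontal} gives
\[
\partial_u\mathbf y=\Bigl(C_u+\sum_{\nu\in\Pi}\langle u,\nu\rangle\frac{z^\nu}{1-z^\nu}C_\nu\Bigr)\mathbf y
\]
with constant matrices $C_u$ and $C_\nu$. So the entries of $\mathbf y$ are $D$-finite.

Take $u=\theta$, and put $y_j=\sum_{\theta(\beta)=j}\|\mathbf y_\beta\|$. The equation gives $jy_j\le C\sum_{i<j}y_i$ for large $j$, with $C$ constant. So $y_j$ grows at most polynomially. A unimodular change of variables puts $P$ inside $\Z_{\ge0}^I$, and the quoted theorem applies.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
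\emph{The formal isomorphism.} For each $m\in M_{eq}(\Q)$ there is a unique $\Phi(m)\in H_\bT^*(X;\Q)[\![P]\!]$ such that
\begin{equation}\label{eq:Phi}
\bS_0\bigl(\Phi(m),h|_X\bigr)=\Tr_h(m)\qquad\text{for all }h .
\end{equation}
Existence follows from Lemma \ref{lem:span} and Propositions \ref{prop:trace}(1) and \ref{prop:match}. Uniqueness follows from Proposition \ref{prop:nondeg} and (H2). For $f\in\cH$ we have $\Phi(f)=\kappa(f)|_{t=\hbar}$. By \eqref{eq:horizontal} and Proposition \ref{prop:trace}(1), $\Phi$ intertwines the two connections.

Write any $f\in\cH$ as $\sum c_if_i$ in $M_{eq}(\Q)$. Applying $\Phi$ and setting $z=0$ gives $f|_X=\sum c_i(0)f_i|_X$. By (H2), the classes $f_i|_X$ generate $H_\bT^*(X;\Q)$. There are at most $\dim H^*(X;\Q)$ of them, so they form a basis. In the bases $f_i$ and $f_i|_X$, the map $\Phi$ is given by a matrix $C$ over $\Q[\lambda,\hbar][\![P]\!]$ with $C(0)=1$. In particular, the $f_i$ are a basis of $M_{eq}(\Q)$.

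\emph{Rationality.} By \eqref{eq:Phi}, Proposition \ref{prop:trace}(2) and Lemma \ref{lem:rational}, the matrix $C$ is rational in $(z,\lambda,\hbar)$. Both connections are regular on the open set where $z$ lies in the torus, $z^\nu\ne1$ for $\nu\in\Pi_0$, and $\hbar\ne0$. A polar divisor of $C$ in this set must be preserved by every $\partial_u$, since otherwise differentiation would raise the order of the pole. Such a divisor is cut out by a polynomial in $\lambda$ and $\hbar$.

For large $j$, the series $C\prod_{\nu\in\Pi_0}(1-z^\nu)^j$ is therefore a Laurent polynomial in $z$. Its coefficients lie in $\Q[\lambda,\hbar]$ and its exponents lie in $P$. So $C$ has entries in $\sK_\Q[\lambda,\hbar]$, and the same argument applies to $C^{-1}$.

Enlarge $R$ so that $C^{\pm1}$ have entries in $\sK_R[\lambda,\hbar]$ and the $f_i|_X$ are a basis of $H^*_\bT(X;R)$. The $f_i$ span $M_{eq}(R)$ and are independent over $\Q$, so they are a basis. Thus $\Phi$ is an isomorphism over $R$. Property (1) follows from Lemma \ref{lem:kappa}.

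\emph{Frobenius on tautological classes.} Enlarge $R$ so that Propositions \ref{prop:nondeg} and \ref{prop:trace}(3) apply to every $p\nmid n$. For $m,h\in\cH$, identity \eqref{eq:Phi} then reduces modulo $p$. Let $b\in\Fp[s,\lambda]^W$ and $f\in\cH$. Propositions \ref{prop:trace}(3) and \ref{prop:steenrod} give
\begin{align*}
\bS_0\bigl(\Phi(\St(b)f),h|_X\bigr)&=\Tr_h\bigl(\St(b)f\bigr)=\Tr_{\St(b)h}(f)\\
&=\bS_0\bigl(\Phi(f),\St(b|_X)\,h|_X\bigr)=\bS_0\bigl(\Sigma_{b|_X}|_{\hbar=t}\,\Phi(f),h|_X\bigr).
\end{align*}
By nondegeneracy and (H2),
\begin{equation}\label{eq:descendant}
\Sigma_{b|_X}|_{\hbar=t}\,\Phi(f)=\Phi\bigl(\St(b)f\bigr).
\end{equation}
Since $\Lambda(b)=\St(b)$ and $\cH$ spans $M_{eq}(\Fp)$, this proves (2) for $a=b$.

\emph{The general case.} By the proof of Lemma \ref{lem:span} and the graded Nakayama lemma, any $a\in(\cA_{\Fp}/\hbar)_0$ is a sum of some $b\in\Fp[s,\lambda]^W$ and of products $gg'$. Here $g$ has weight $\nu\in\Pi_0$ and $g'$ has weight $-\nu$. Such a product vanishes in $M_{eq}(\Fp)/\hbar$, so $\bar a=b|_X$.

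For $m\in\cA_0$, the trace relation and the centrality of $\Lambda(g)$ give
\[
\Lambda(g)\Lambda(g')m=z^{p\nu}\Lambda(g')m\Lambda(g)=z^{p\nu}\Lambda(g)\Lambda(g')m
\]
in $M_{eq}(\Fp)$. The element $1-z^{p\nu}=(1-z^\nu)^p$ is invertible, so $\Lambda(gg')$ acts by zero. Hence $\Lambda(a)$ acts as $\Lambda(b)$, and (2) follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poles}]
By Theorem \ref{thm:shift}, the Gram matrix of $\bS_0$ conjugates $\Sigma_a|_{\hbar=t}$ to the transpose of multiplication by $\St(a)$, which does not depend on $z$. By Lemma \ref{lem:rational} and Proposition \ref{prop:nondeg}, the Gram matrix and its inverse are reductions of fixed rational matrices over $\Q$. Their denominators give the bound.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BL} S. Bai and J. H. Lee, \emph{3D mirror symmetry in positive characteristic}, arXiv preprint, March 2025.
\bibitem{BLP} S. Bai, J. H. Lee and D. Pomerleano, \emph{Arithmetic geometry of quantum connections on Calabi--Yau 3-folds}, arXiv:2601.01654.
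\bibitem{BCNZ} J. P. Bell, S. Chen, K. D. Nguyen and U. Zannier, \emph{D-finiteness, rationality, and height III: multivariate P\'olya--Carlson dichotomy}, arXiv:2306.02590.
\bibitem{BFN} A. Braverman, M. Finkelberg and H. Nakajima, \emph{Towards a mathematical definition of Coulomb branches of 3-dimensional $\mathcal N=4$ gauge theories, II}, Adv. Theor. Math. Phys. 22 (2018).
\bibitem{BMO} A. Braverman, D. Maulik and A. Okounkov, \emph{Quantum cohomology of the Springer resolution}, Adv. Math. 227 (2011).
\bibitem{CK} I. Ciocan-Fontanine and B. Kim, \emph{Wall-crossing in genus zero quasimap theory and mirror maps}, Algebr. Geom. 1 (2014).
\bibitem{CB} W. Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. 126 (2001).
\bibitem{DKK} H. Dinkins, I. Karpov and V. Krylov, \emph{The quantum Hikita conjecture via quasimaps}, arXiv:2608.16746.
\bibitem{EV} P. Etingof and A. Varchenko, \emph{Periodic and quasi-motivic pencils of flat connections}, arXiv preprint, 2024.
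\bibitem{GO} D. Gaiotto and T. Okazaki, \emph{Sphere correlation functions and Verma modules}, J. High Energy Phys. (2020).
\bibitem{HP} T. Hausel and N. Proudfoot, \emph{Abelianization for hyperk\"ahler quotients}, Topology 44 (2005).
\bibitem{Iri} H. Iritani, \emph{Shift operators and toric mirror theorem}, Geom. Topol. 21 (2017).
\bibitem{Kal} D. Kaledin, \emph{Geometry and topology of symplectic resolutions}, Proc. Sympos. Pure Math. 80 (2009).
\bibitem{KMP} J. Kamnitzer, M. McBreen and N. Proudfoot, \emph{The quantum Hikita conjecture}, Adv. Math. 390 (2021).
\bibitem{Lee} J. H. Lee, \emph{Quantum Steenrod operations of symplectic resolutions}, arXiv:2312.02100.
\bibitem{LT} J. Li and G. Tian, \emph{Comparison of algebraic and symplectic Gromov--Witten invariants}, Asian J. Math. 3 (1999).
\bibitem{Lon} G. Lonergan, \emph{Steenrod operators, the Coulomb branch and the Frobenius twist}, Compos. Math. 157 (2021).
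\bibitem{MO} D. Maulik and A. Okounkov, \emph{Quantum groups and quantum cohomology}, Ast\'erisque 408 (2019).
\bibitem{MS} D. McDuff and D. Salamon, \emph{$J$-holomorphic curves and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.
\bibitem{MN} K. McGerty and T. Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. 212 (2018).
\bibitem{Nam} Y. Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. 156 (2011).
\bibitem{Oko} A. Okounkov, \emph{Lectures on K-theoretic computations in enumerative geometry}, IAS/Park City Math. Ser. 24 (2017).
\bibitem{OAI} OpenAI, \emph{The equivariant cohomological Hikita conjecture for arbitrary quivers}, preprint, September 2026, github.com/openai/math.
\bibitem{Sei} P. Seidel, \emph{P-curvature from a TQFT viewpoint}, arXiv:2611.07943.
\bibitem{SW} P. Seidel and N. Wilkins, \emph{Covariant constancy of quantum Steenrod operations}, J. Fixed Point Theory Appl. 24 (2022).
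\bibitem{Sie} B. Siebert, \emph{Algebraic and symplectic Gromov--Witten invariants coincide}, Ann. Inst. Fourier 49 (1999).
\bibitem{Webb} R. Webb, \emph{Abelianization and quantum Lefschetz for orbifold quasimap $I$-functions}, arXiv:2109.12223.
\bibitem{Web} B. Webster, \emph{Koszul duality between Higgs and Coulomb categories $\mathcal O$}, arXiv:1611.06541.
\bibitem{Wee} A. Weekes, \emph{Generators for Coulomb branches of quiver gauge theories}, arXiv:1903.07734.
\bibitem{Xu} G. Xu, \emph{Quantum Kirwan map and quantum Steenrod operation}, arXiv preprint, 2024.
\bibitem{Zha} K. Zhang, \emph{Analytical traces on Coulomb branches of quiver gauge theories}, arXiv:2510.20045.
\bibitem{Zho} Y. Zhou, \emph{Quasimap wall-crossing for GIT quotients}, Invent. Math. 227 (2022).
\bibitem{pc} \emph{The $p$-curvature of the quantum connection}, arXiv:2612.31338.
\end{thebibliography}

\end{document}
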